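\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{algorithm}[theorem]{Algorithm}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\step}[1]{\par\medskip\noindent{\it Step #1:}}

\title{\Large Hardness of Factoring Polynomials with Few Terms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Prompted by a question of Gao and Lauder, we study the complexity of
detecting factors of sparse polynomials over finite fields. Earlier
hardness results use polynomials whose number of terms grows with the
input. We show that three terms are enough: in every fixed
characteristic, deciding whether a trinomial has a linear factor is
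NP-complete, and counting its linear factors is \#P-complete. Unless
P $=$ NP, this gives a negative answer, for fields of small
characteristic, to a question of Kaltofen and Cox. It follows that
reducibility and absolute reducibility are NP-hard for bivariate
polynomials with five terms. A second construction shows that these
decision problems remain hard when the coefficients lie in a fixed prime
field, such as $\F_2$, and the number of terms is bounded by an absolute
constant.
\end{abstract}

\section{Introduction}\label{sec-intro}

A polynomial with few terms has a short description even when its degree
is enormous, and one would like to find its factors in time polynomial in
the length of that description. Gao and Lauder \cite{GL01} approached
this problem through Newton polytopes. They proved that decomposability
of integral polygons is NP-complete, and ended by asking whether the same
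is true of the reducibility of sparse polynomials, singling out finite
fields as a case in which the answer was unknown. Their hard polygons
have many edges. For a polynomial with a bounded number of terms the
polygon has a bounded number of edges, and one might hope that its
factors are then easy to detect.

In characteristic zero there is good evidence for this hope. Lenstra
\cite{Len99} finds the factors of bounded degree of any sparse univariate
polynomial over a number field in polynomial time. For integer
polynomials with a bounded number of terms and bounded coefficients,
Filaseta, Granville and Schinzel \cite{FGS08} test irreducibility in the
non-reciprocal case, and compute greatest common divisors in the
cyclotomic-free case, in time nearly linear in the logarithm of the
degree.

Over a finite field $\F_q$ the complexity of even the simplest question
has been unknown. Whether a binomial has a root is decided by one
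exponentiation. Can one decide in time $(\log q)^{O(1)}$ whether a
\emph{trinomial} of degree less than $q$ has a root in $\F_q$? Bi, Cheng
and Rojas \cite{BCR16} attribute this question to Kaltofen and to Cox.
They give an algorithm for polynomials with $t$ terms which runs in time
$2^{O(t)}q^{(t-2)/(t-1)+o(1)}$, that is, about $\sqrt q$ for trinomials.

Many related problems are known to be hard when the number of terms is
allowed to grow. This line of work begins with Plaisted \cite{Pla84}.
Root detection is NP-hard over the fields $\F_{2^k}$ by Kipnis and Shamir
\cite{KiSh99}, and over prime fields, under randomized reductions, by
\cite{BCR16}. Counting problems are treated in \cite{GKS96} and
squarefreeness in \cite{KaSh99}. Kaltofen and Koiran \cite{KK05} proved
that bivariate reducibility is NP-hard under randomized reductions, and
Cao et al.\ \cite{CFGHQ26} gave a deterministic reduction valid over
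every field. Univariate reducibility over the integers has recently been
shown to be NP-hard as well \cite{CGHN26}. In all these reductions the
clauses or equations of the instance are written down as terms of the
polynomial. To our knowledge none of the problems was known to be hard
for any fixed number of terms.

We show that over finite fields bounding the number of terms does not
help. Our main result, Theorem~\ref{thm-main}, is that \emph{for every
prime $p$, deciding whether a trinomial over a finite field of
characteristic $p$ has a root in that field is NP-complete}. The number
three is best possible unless P $=$ NP. The instance is stored in a
single coefficient, and the hard trinomials all have the form
\[ wX^{M-1}-X^{Q-1}+1, \]
with $Q$ a power of $p$. We then prove in Theorem~\ref{thm-prime} that
the instance can be stored in the exponents instead: the problem is
NP-complete for polynomials with coefficients in $\F_p$ and a bounded
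number of terms. Theorem~\ref{thm-red} draws the consequences for
reducibility. It is NP-hard for bivariate polynomials with five terms,
and for bivariate polynomials over $\F_2$ with a bounded number of terms.
All our reductions are deterministic and use no unproved hypothesis.

Three ideas come from earlier work. Encoding a quadratic system as a
univariate equation over an extension field is the method of Kipnis and
Shamir \cite{KiSh99}. The hardness of finding a matrix of low rank in a
linear space is studied by Buss, Frandsen and Shallit \cite{BFS99}.
Character sums were used to make a reduction deterministic by Cheng and
Wan \cite{CW12}. What we add is the observation that two terms can
express an arbitrary linear condition, that one more term can express the
condition of having rank one, and that a single variable can serve both
purposes.

We should say what is not settled here. Our fields have large degree over
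$\F_p$, so the question of Kaltofen and Cox remains open for prime $q$.
The question of Gao and Lauder remains open for the reducibility of
\emph{univariate} polynomials over finite fields, as recorded in
\cite{KK05,CGHN26}. In one variable our results concern linear factors,
repeated factors and the number of factors.

Section~\ref{sec-prel} collects the background and states the problems.
Section~\ref{sec-tri} treats trinomials, and Section~\ref{sec-prime}
polynomials with coefficients in the prime field. The applications to
reducibility are in Section~\ref{sec-appl}, where we also return to
Newton polygons.

\section{Sparse polynomials and finite fields}\label{sec-prel}

\subsection{Background algebra}

Throughout the paper $p$ is a fixed prime. We write $\Tr_{K/E}$ for the
trace of an extension $K/E$ of finite fields. The following facts are
standard; see \cite{LN97}.

\begin{enumerate}
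\item[(F1)] If $m$ and $n$ are coprime, then
$\F_{r^{mn}}=\F_{r^m}\otimes_{\F_r}\F_{r^n}$. In particular, a basis of
$\F_{r^m}$ over $\F_r$ is a basis of $\F_{r^{mn}}$ over $\F_{r^n}$, and
the Galois group of $\F_{r^{mn}}/\F_r$ is the direct product of those of
the two factors.
\item[(F2)] Every $E$-linear map $K\to E$ has the form
$u\mapsto\Tr_{K/E}(wu)$ for a unique $w\in K$.
\item[(F3)] Let $E=\F_Q$ and $v\in K$. The equation $z^Q-z=v$ has a
solution $z\in K$ iff $\Tr_{K/E}(v)=0$. Its solutions then form a coset
of $E$.
\end{enumerate}

The one deep result that we need is Katz's estimate
\cite[Theorem 1]{Kat89} for the sum of a character along a line.

\begin{theorem}[Katz]\label{thm-katz}
Let $K$ be an extension of degree $k$ of $E=\F_Q$, let $z\in K$ satisfy
$K=E(z)$, and let $\chi$ be a nontrivial multiplicative character of $K$.
If $k\ge2$, then
\[ \Big|\sum_{c\in E}\chi(z+c)\Big|\le (k-1)\sqrt Q. \]
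\end{theorem}

\subsection{The computational problems}

A finite field of characteristic $p$ is given by an irreducible
polynomial over $\F_p$. Since $p$ is fixed, a field of any prescribed
degree $k$ can be constructed deterministically in time polynomial in $k$
\cite{Sho90}, and its subfields can be found by linear algebra. A
polynomial is given as the list of its nonzero terms, with exponents in
binary. For each fixed $t$ we consider two problems.

\begin{problem}{\sc Root}$(t)$\\
Input: A finite field $K$ of characteristic $p$ and a polynomial
$f\in K[X]$ with at most $t$ terms.\\
Question: Does $f$ have a root in $K$?
\end{problem}

\begin{problem}{\sc Reducible}$(t)$\\
Input: A finite field $K$ of characteristic $p$ and a polynomial
$f\in K[X,Y]$ with at most $t$ terms.\\
Question: Is $f$ a product of two nonconstant polynomials over $K$?
\end{problem}

The problem {\sc Root}$(t)$ is in NP, since a proposed root can be
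checked by repeated squaring. The problem {\sc Root}$(2)$ is in P, since
$X^a-c$ with $c\ne0$ has a root in $\F_q$ iff
$c^{(q-1)/\gcd(a,q-1)}=1$. Hardness for NP will always refer to
deterministic polynomial-time many-one reductions, and hardness for \#P
to deterministic polynomial-time Turing reductions.

\subsection{A preliminary result}\label{sec-forms}

We shall reduce from the satisfiability of Boolean circuits built from
NAND gates. This problem is NP-complete, and counting the satisfying
assignments is \#P-complete \cite{Val79}.

Let $C$ be such a circuit. Number its wires, that is, its inputs and
gates, from $1$ to $\nu$, with wire $\nu$ the output. Let
$B_1,\ldots,B_h$ be the following bilinear forms in
$a=(a_0,\ldots,a_\nu)$ and $b=(b_0,\ldots,b_\nu)$:
\[
\begin{array}{ll}
a_ib_j-a_jb_i & \mbox{for } 0\le i<j\le\nu,\\
a_ib_i-a_ib_0 & \mbox{for } 1\le i\le\nu,\\
a_kb_0+a_ib_j-a_0b_0 \quad& \mbox{for each gate $k$ with incoming wires $i,j$},\\
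a_\nu b_0-a_0b_0. &
\end{array}
\]

\begin{lemma}\label{lem-forms}
Over any field, the pairs of nonzero vectors $(a,b)$ at which
$B_1,\ldots,B_h$ all vanish are exactly the pairs
$(\lambda(1,x),\mu(1,x))$, where $\lambda$ and $\mu$ are nonzero scalars
and $x\in\{0,1\}^\nu$ lists the values of the wires under a satisfying
assignment of $C$.
\end{lemma}

\begin{proof}
Pairs of the stated shape are clearly common zeros. Conversely, the first
group of forms makes $b$ a nonzero multiple of $a$, and after scaling we
may assume $b=a$. The second group gives $a_i^2=a_ia_0$ for all $i$. As
$a\ne0$, this forces $a_0\ne0$, and we may assume $a_0=1$. Then every
$a_i$ is $0$ or $1$, and the remaining forms say that $a_k=1-a_ia_j$ at
each gate and that $a_\nu=1$.
\end{proof}

\section{Roots of trinomials}\label{sec-tri}

By (F1), an element of $\F_{p^{mn}}$ with $\gcd(m,n)=1$ may be viewed as
an $m\times n$ matrix over $\F_p$. The matrices of rank one are the
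products $ab$ with $a\in\F_{p^m}^*$ and $b\in\F_{p^n}^*$. They form a
multiplicative group, and so are the values of a single monomial. On the
other hand, by (F2) and (F3), any linear condition on a matrix $u$ can be
expressed as the solvability of an equation $z^Q-z=wu$ in a larger field.
The algorithm below combines these two remarks by taking $u$ to be a
power of $z$ itself.

\begin{algorithm}\label{alg-tri}
{\bf (Trinomial)}\\
{\it Input:} A circuit $C$ with $\nu$ wires.\\
{\it Output:} A field $K$ and a trinomial $f\in K[X]$.

\step{1} Set $m=\nu+1$, $n=\nu+2$, $e=6mn+1$, $Q=p^e$ and $q=Q^{mn}$.
Construct $K=\F_q$ and its subfields $E=\F_Q$ and $L=\F_{p^{mn}}$. Choose
bases $\alpha_0,\ldots,\alpha_\nu$ of $\F_{p^m}$ and
$\beta_0,\ldots,\beta_{\nu+1}$ of $\F_{p^n}$ over $\F_p$.

\step{2} Let $V\subset L$ be the $\F_p$-space of all elements
$\sum u_{ij}\alpha_i\beta_j$ such that $u_{i,\nu+1}=0$ for every $i$ and
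the $u_{ij}$ satisfy the linear equations obtained from
$B_1=\cdots=B_h=0$ by writing $u_{ij}$ for $a_ib_j$.

\step{3} Choose an $\F_p$-linear map $\Lambda:L\to E$ with kernel $V$.
Find $w\in K$ such that $\Tr_{K/E}(wu)=\Lambda(u)$ for all $u\in L$.

\step{4} Set $N=(p^m-1)(p^n-1)/(p-1)$ and $M=(q-1)/N$. Return $K$ and
\[ f=wX^{M-1}-X^{Q-1}+1. \]
\end{algorithm}

We first check that the steps can be carried out. The map $\Lambda$
exists because $e\ge mn$. Since $\gcd(e,mn)=1$, an $\F_p$-basis of $L$ is
an $E$-basis of $K$. Hence $\Lambda$ extends to an $E$-linear map
$K\to E$, and $w$ exists by (F2). The subgroup
\[ \Gamma=\F_{p^m}^*\,\F_{p^n}^* \]
of $L^*$ has order $N$, as its two factors meet in $\F_p^*$. So $M$ is an
integer, and $x\mapsto x^M$ maps $K^*$ onto $\Gamma$. The field $K$ has
degree $mne=O(\nu^4)$ over $\F_p$, and once it is constructed the rest is
linear algebra and integer arithmetic. Thus the algorithm runs in
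deterministic polynomial time.

To apply Theorem~\ref{thm-katz} we must know that certain elements lie in
no proper subfield.

\begin{lemma}\label{lem-gen}
For every $u\in L^*$ we have $E(wu)=K$.
\end{lemma}

\begin{proof}
The elements of $V$ are symmetric $m\times m$ matrices, bordered by a
zero column, which also satisfy $u_{11}=u_{10}$. Hence
$\dim V<m(m+1)/2=mn/2$, and the $\F_p$-linear map $y\mapsto\Lambda(uy)$
on $L$ has rank greater than $mn/2$.

Suppose that $wu$ lies in $K'=\F_{Q^k}$, where $k$ is a proper divisor of
$mn$. For $y\in L$ we then have
\[ \Lambda(uy)=\Tr_{K/E}(wuy)=\Tr_{K'/E}\big(wu\,\Tr_{K/K'}(y)\big). \]
Every automorphism of $K$ preserves $L$, so $\Tr_{K/K'}(y)$ lies in
$L\cap K'=\F_{p^k}$. The map $y\mapsto\Lambda(uy)$ therefore has rank at
most $k\le mn/2$, a contradiction.
\end{proof}

In particular $w\ne0$. Since $1<Q<M<q$, the polynomial $f$ is a trinomial
of degree less than $q$.

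\begin{proposition}\label{prop-count}
Let $S$ be the number of satisfying assignments of $C$, and let $R$ be
the number of distinct roots in $K$ of the trinomial returned by
Algorithm~\ref{alg-tri}. Then $R=0$ iff $S=0$, and
\[ \Big|\frac{RN}{(p-1)Q}-S\Big|<\frac12. \]
\end{proposition}

\begin{proof}
Consider an element $ab$ of $\Gamma$, with $a=\sum a_i\alpha_i$ and
$b=\sum b_j\beta_j$ nonzero. Its coordinates are $u_{ij}=a_ib_j$, so it
lies in $V$ iff $b_{\nu+1}=0$ and $B_1,\ldots,B_h$ vanish at the
coordinate vectors of $a$ and $b$. By Lemma~\ref{lem-forms}, each
satisfying assignment accounts for exactly $p-1$ such elements, which
differ by scalars, and there are no others. Hence
\begin{equation}\label{eq-gamma}
|\Gamma\cap V|=(p-1)S.
\end{equation}

Since $f(0)=1$, the roots of $f$ in $K$ are the elements $x\in K^*$ with
\[ x^Q-x=wx^M. \]
If $x$ is a root, then $u=x^M$ lies in $\Gamma$, and
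$\Lambda(u)=\Tr_{K/E}(x^Q-x)=0$. Therefore
\[ R=\sum_{u\in\Gamma\cap V}R_u,\qquad
   R_u=|\{x\in K^*: x^Q-x=wu,\ x^M=u\}|. \]
In particular $R=0$ when $S=0$.

Fix $u\in\Gamma\cap V$. Then $\Tr_{K/E}(wu)=0$, so by (F3) the solutions
of $x^Q-x=wu$ form a coset $z+E$ in $K$. The field $E(z)$ contains $wu$,
and so equals $K$ by Lemma~\ref{lem-gen}. In particular $0\notin z+E$.
Choose $x_0\in K^*$ with $x_0^M=u$. For $x\in K^*$ we have $x^M=u$ iff
$x/x_0$ is an $N$th power. Summing over the $N$ characters $\chi$ of
$K^*$ with $\chi^N=1$ gives
\[ R_u=\frac1N\sum_{\chi}\overline{\chi(x_0)}\sum_{c\in E}\chi(z+c). \]
The trivial character contributes $Q/N$, and Theorem~\ref{thm-katz}
applies to each of the others. Thus $|R_u-Q/N|\le mn\sqrt Q$. There are
at most $N$ values of $u$, so by (\ref{eq-gamma}),
\[ \Big|\frac{RN}{(p-1)Q}-S\Big|\le\frac{N^2mn}{\sqrt Q}. \]
Finally $N<p^{m+n}$, $2mn\le p^{m+n}$ and $m+n\le mn$. Hence
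\[ 2N^2mn<p^{3(m+n)}\le p^{3mn}<\sqrt Q, \]
which proves the inequality. It shows that $R>0$ when $S\ge1$.
\end{proof}

\begin{theorem}\label{thm-main}
For every prime $p$, the problem {\sc Root}$(3)$ is {\em NP}-complete.
Counting the distinct roots of a trinomial in a given finite field of
characteristic $p$ is {\em \#P}-complete.
\end{theorem}

\begin{proof}
The two problems lie in NP and \#P respectively. By
Proposition~\ref{prop-count}, the trinomial returned by
Algorithm~\ref{alg-tri} has a root in $K$ iff $C$ is satisfiable, and $S$
is the integer nearest to $RN/((p-1)Q)$.
\end{proof}

\noindent{\bf Remark}. From any root $x$ one reads off a satisfying
assignment, by writing $x^M$ in the basis $\alpha_i\beta_j$. So finding
a root is as hard as finding a satisfying assignment, even when a root is
promised to exist.

\section{Coefficients in the prime field}\label{sec-prime}

In Algorithm~\ref{alg-tri} the circuit is recorded in the coefficient
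$w$. When the coefficients must lie in $\F_p$, only the exponents are
available. The device we use is the identity
\[ (1+\varepsilon u)^{p^{s_1}+\cdots+p^{s_k}}
   =1+\varepsilon\,(u^{p^{s_1}}+\cdots+u^{p^{s_k}})+\varepsilon^2(\cdots)+\cdots, \]
which holds whenever $\varepsilon^{p^{s_i}}=\varepsilon$ for all $i$. It
turns an arbitrary sum of conjugates of $u$ into the linear coefficient
of a single power, and that coefficient can be extracted by a trace. In
Section~\ref{sec-system} we use this to encode a circuit in thirteen
short equations. In Section~\ref{sec-one} we merge them into one equation
in one variable.

\subsection{A system of thirteen equations}\label{sec-system}

Put $r=p^3$ and $F=\F_r$, and let $\sigma$ be the automorphism
$x\mapsto x^r$ of the algebraic closure of $F$. Fix a prime $\ell$
dividing $p^2+p+1$. Then $\ell$ is odd, $\ell\ne p$, and $\ell$ divides
$r-1$. Consequently the $\ell$-part of $r^{\ell^j}-1$, that is, the
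largest power of $\ell$ dividing it, is $\ell^j$ times the $\ell$-part of
$r-1$.

Let $C$ be a circuit with $\nu$ wires. To the forms $B_1,\ldots,B_h$ of
Section~\ref{sec-forms} adjoin $B_0=a_0b_0$. Let
$c_{ijk}\in\{0,\ldots,p-1\}$ be the coefficient of $a_ib_j$ in $B_k$,
reduced modulo $p$, and put $\Delta=\sum c_{ijk}$. Choose the following
parameters:
\begin{itemize}
\item $m=p\ell\nu+1$ and $n=2m-1$;
\item $e$, the least power of $p$ greater than $h$;
\item $g$, the least power of $\ell$ greater than $\Delta$;
\item $\rho$, the $\ell$-part of $r^g-1$, and $d=g\rho$.
\end{itemize}
All of them are bounded by a polynomial in $\nu$. The integers $m,n,e,d$
are pairwise coprime, and $m\equiv n\equiv1\pmod p$. Let $s(i,j,k)$ be
the integer in $[0,mned)$ which is congruent to $i$, $j$, $k$ and $0$
modulo $m$, $n$, $e$ and $d$ respectively. Set
\[ J=\sum_{i,j,k}c_{ijk}\,r^{s(i,j,k)},\qquad q=r^{pmned}. \]
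The integers $J$ and $q$ have polynomially many digits.

The unknowns of our system are $\eta\in\F_q^*$ and ten elements
$\alpha,a,\beta,b,y,\varepsilon,\varepsilon',\zeta,v,z$ of $\F_q$. We use
$\gamma$ as an abbreviation for $\sigma y-y$. The equations are
\begin{gather}
\sigma^m\alpha=\alpha,\quad \sigma^ma=a,\quad
\sigma^n\beta=\beta,\quad \sigma^nb=b, \label{eq-1}\\
\sigma^ey=y+1, \label{eq-2}\\
\sigma^d\varepsilon=\varepsilon,\quad \varepsilon\varepsilon'=1,\quad
\sigma^g\varepsilon=\zeta\varepsilon,\quad \sigma^g\zeta=\zeta,\quad
v\,(\sigma^{g/\ell}\zeta-\zeta)=1, \label{eq-3}\\
\eta=1+\varepsilon\alpha\beta\gamma, \label{eq-4}\\
\sigma^{mned}z=z,\quad
\sigma^{eg}z-z=\varepsilon'\eta^Jab-\gamma. \label{eq-5}
\end{gather}
Equations (\ref{eq-2}) and (\ref{eq-3}) do not determine $\gamma$ and
$\varepsilon$. The next two lemmas show that every solution has the
properties we need.

\begin{lemma}\label{lem-gamma}
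Equation (\ref{eq-2}) has a solution in $\F_q$. For every solution,
$\gamma$ lies in $\F_{r^e}$, and
$\gamma,\sigma\gamma,\ldots,\sigma^{e-1}\gamma$ are linearly independent
over $F$.
\end{lemma}

\begin{proof}
A solution $y$ in the algebraic closure satisfies $\sigma^{ep}y=y+p=y$,
so it lies in $\F_q$. Moreover
$\sigma^e\gamma=\sigma(y+1)-(y+1)=\gamma$. As $e$ is a power of $p$, we
have $(\sigma-1)^e\gamma=(\sigma^e-1)\gamma=0$, whereas
\[ (\sigma-1)^{e-1}\gamma=(\sigma-1)^ey=\sigma^ey-y=1. \]
Thus the minimal polynomial of $\sigma$ on $\gamma$, over $F$, has
degree $e$.
\end{proof}

\begin{lemma}\label{lem-eps}
Equations (\ref{eq-3}) have a solution in $\F_q$. For every solution,
$\varepsilon$ lies in $\F_{r^d}$ but not in $F$, and
\[ \Tr_{\F_{r^d}/\F_{r^g}}(\varepsilon^i)=0\qquad\mbox{for } 0<|i|\le g. \]
\end{lemma}

\begin{proof}
Take $\zeta\in\F_{r^g}^*$ of order $\rho$. The $\ell$-part of
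$r^{g/\ell}-1$ is $\rho/\ell$, so $\sigma^{g/\ell}\zeta\ne\zeta$ and $v$
exists. Take $\varepsilon$ in the algebraic closure with
$\varepsilon^{r^g-1}=\zeta$. Then
$\sigma^d\varepsilon=\zeta^\rho\varepsilon=\varepsilon$, and we have a
solution in $\F_q$.

Now consider any solution. The element $\zeta$ lies in $\F_{r^g}$ but not
in $\F_{r^{g/\ell}}$. Since $g$ is a power of $\ell$, it has $g$ distinct
conjugates over $F$. These are powers of $\zeta$ different from $1$, so
the order of $\zeta$ exceeds $g$. We have $\varepsilon\ne0$ and
$\sigma^{gk}\varepsilon=\zeta^k\varepsilon$ for all $k\ge0$. Taking $k=1$
shows that $\varepsilon\notin F$, and taking $k=\rho$ shows that
$\zeta^\rho=1$. The trace of $\varepsilon^i$ is therefore
$\varepsilon^i\sum_{0\le k<\rho}\zeta^{ik}$. This vanishes for
$0<|i|\le g$, because then $\zeta^i\ne1$.
\end{proof}

\begin{proposition}\label{prop-system}
The system (\ref{eq-1})--(\ref{eq-5}) has a solution iff $C$ is
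satisfiable.
\end{proposition}

\begin{proof}
Suppose first that (\ref{eq-1})--(\ref{eq-4}) hold, and let us determine
when (\ref{eq-5}) can be solved for $z$. Put $K_1=\F_{r^{mned}}$ and
$K_0=\F_{r^{eg}}$, and write $\Tr$ for $\Tr_{K_1/K_0}$. By (F3), a
solution $z$ exists iff
\begin{equation}\label{eq-trace}
\Tr(\varepsilon^{-1}\eta^Jab)=\Tr(\gamma).
\end{equation}
As $\gamma\in K_0$, the right side is $mn\rho\gamma=\rho\gamma$.

By the choice of $s(i,j,k)$,
\[ \eta^J=\prod_{i,j,k}\big(1+\varepsilon\,
   \sigma^i(\alpha)\,\sigma^j(\beta)\,\sigma^k(\gamma)\big)^{c_{ijk}}
   =\sum_{l=0}^{\Delta}u_l\,\varepsilon^l, \]
where every $u_l$ lies in $\F_{r^{mne}}$ and
\[ u_1=\sum_{i,j,k}c_{ijk}\,\sigma^i(\alpha)\,\sigma^j(\beta)\,\sigma^k(\gamma). \]
By (F1), for $u\in\F_{r^{mne}}$ and $u'\in\F_{r^d}$ we have
\[ \Tr(uu')=\Tr_{\F_{r^{mne}}/\F_{r^e}}(u)\;\Tr_{\F_{r^d}/\F_{r^g}}(u'). \]
Apply this with $u=u_lab$ and $u'=\varepsilon^{l-1}$. Since $\Delta<g$,
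Lemma~\ref{lem-eps} shows that only $l=1$ contributes to the left side of
(\ref{eq-trace}). Define vectors $\hat a,\hat b\in F^{\nu+1}$ by
\[ \hat a_i=\Tr_{\F_{r^m}/F}\big(a\,\sigma^i(\alpha)\big),\qquad
   \hat b_j=\Tr_{\F_{r^n}/F}\big(b\,\sigma^j(\beta)\big). \]
Using (F1) once more, we obtain
\[ \Tr(\varepsilon^{-1}\eta^Jab)=\rho\,\Tr_{\F_{r^{mne}}/\F_{r^e}}(u_1ab)
   =\rho\sum_{k=0}^{h}B_k(\hat a,\hat b)\,\sigma^k(\gamma). \]
Now $\rho$ is prime to $p$ and $h<e$. By Lemma~\ref{lem-gamma}, condition
(\ref{eq-trace}) is therefore equivalent to
\begin{equation}\label{eq-bil}
B_0(\hat a,\hat b)=1,\qquad
B_1(\hat a,\hat b)=\cdots=B_h(\hat a,\hat b)=0.
\end{equation}

If the system has a solution, then (\ref{eq-bil}) holds. The vectors
$\hat a$ and $\hat b$ are then nonzero, and $C$ is satisfiable by
Lemma~\ref{lem-forms}.

Conversely, let $x$ list the wire values under a satisfying assignment.
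Solve (\ref{eq-2}) and (\ref{eq-3}) by the two preceding lemmas. Let
$\alpha$ and $\beta$ generate normal bases of $\F_{r^m}$ and $\F_{r^n}$
over $F$. Since $m,n>\nu$, by (F2) we can choose $a\in\F_{r^m}$ and
$b\in\F_{r^n}$ with $\hat a=\hat b=(1,x)$. Define $\eta$ by (\ref{eq-4}).
It is nonzero, because $\alpha\beta\gamma\in\F_{r^{mne}}$ while
$\varepsilon\notin F=\F_{r^d}\cap\F_{r^{mne}}$. Condition (\ref{eq-bil})
holds, so (\ref{eq-5}) can be solved.
\end{proof}

\subsection{Passing to one variable}\label{sec-one}

Different powers of one variable are independent only when they range
over groups of coprime orders. We shall use subgroups of several
extensions of $\F_q$, and bring their elements down to $\F_q$ by traces.
For a prime $s\ge5$ put
\[ N_s=\frac{q^s-1}{(q-1)\gcd(s,q-1)}, \]
and let $U_s$ be the subgroup of order $N_s$ in $\F_{q^s}^*$.

\begin{lemma}\label{lem-sub}
The numbers $q-1$ and $N_s$, for primes $s\ge5$, are pairwise coprime
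integers. If $q\ge s^2$, then $\Tr_{\F_{q^s}/\F_q}$ maps $U_s$ onto
$\F_q$.
\end{lemma}

\begin{proof}
The integer $(q^s-1)/(q-1)$ is congruent to $s$ modulo $q-1$. When $s$
divides $q-1$, it is also congruent to $s$ modulo $s^2$, as $s$ is odd.
Hence $N_s$ is an integer prime to $q-1$. It follows that $q$ has order
exactly $s$ modulo every prime factor of $N_s$, so different $N_s$ are
coprime.

Write $\Tr$ for the trace from $\F_{q^s}$ to $\F_q$, and let $\psi$ be a
nontrivial additive character of $\F_q$. The number of $u\in U_s$ with a
given trace $\tau$ is
\[ \frac1q\sum_{c\in\F_q}\psi(-c\tau)\sum_{u\in U_s}\psi(\Tr(cu)). \]
For $c\ne0$ the inner sum is the average of the Gauss sums over
$\F_{q^s}$ belonging to the multiplicative characters trivial on $U_s$.
So its absolute value is at most $q^{s/2}$, and the number in question is
at least
\[ N_s/q-q^{s/2}>q^{s-2}/s-q^{s/2}\ge0. \]
The last inequality uses $s\ge5$ and $q\ge s^2$.
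\end{proof}

\begin{theorem}\label{thm-prime}
There is an absolute constant $t_0$ such that, for every prime $p$, the
problem {\sc Root}$(t_0)$ is {\em NP}-complete even for polynomials with
coefficients in $\F_p$ and nonzero constant term.
\end{theorem}

\begin{proof}
Given a circuit $C$, form the system of Section~\ref{sec-system}. Let
$s_1<\cdots<s_{11}$ be the primes from $5$ to $41$, and note that
$q\ge41^2$. Let $K$ be the extension of $\F_q$ of degree
$s_1\cdots s_{11}$. Define polynomials over $\F_p$ by
\[ H=X^{(|K|-1)/(q-1)},\qquad
   \Theta_i=X^{(|K|-1)/N_{s_i}},\qquad
   T_i=\sum_{0\le j<s_i}\Theta_i^{\,q^j}\qquad(1\le i\le11). \]
The group $K^*$ is cyclic, so by the first part of Lemma~\ref{lem-sub}
the map
\[ x\longmapsto\big(H(x),\Theta_1(x),\ldots,\Theta_{11}(x)\big) \]
sends $K^*$ onto $\F_q^*\times U_{s_1}\times\cdots\times U_{s_{11}}$. The
value $T_i(x)$ is the trace of $\Theta_i(x)$ from $\F_{q^{s_i}}$ to
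$\F_q$. By the second part of the lemma, the map
$x\mapsto(H(x),T_1(x),\ldots,T_{11}(x))$ sends $K^*$ onto
$\F_q^*\times\F_q^{11}$.

Move everything to the left side in each of the thirteen equations.
Substitute $H$ for $\eta$, and $T_1,\ldots,T_{10}$ for the other ten
unknowns. This gives polynomials $A_1,\ldots,A_{13}\in\F_p[X]$, whose
values on $K^*$ lie in $\F_q$. Put $\Theta=\Theta_{11}$ and
\[ G=(\Theta-1)\sum_{i=1}^{13}\Theta^iA_i+T_{11}-42. \]
We claim that $G$ has a root in $K^*$ iff the system has a solution.

Let $x\in K^*$ and $\theta=\Theta(x)\in U_{41}$. If $\theta=1$, then
$G(x)=41-42\ne0$. If $\theta\ne1$, then $\theta\notin\F_q$, since
$N_{41}$ is prime to $q-1$. So $\theta$ has degree $41$ over $\F_q$. Now
$G(x)$ is the value at $Z=\theta$ of the polynomial
\[ (Z-1)\sum_{i=1}^{13}A_i(x)Z^i+T_{11}(x)-42\ \in\ \F_q[Z], \]
which has degree at most $14$. Hence $G(x)=0$ iff this polynomial is
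zero. In both cases we find that $G(x)=0$ iff $T_{11}(x)=42$ and
$A_1(x)=\cdots=A_{13}(x)=0$. The claim follows from the surjectivity
established above.

It remains to count terms. After $\gamma$ is expanded, each equation has
at most five terms. Each term is, up to sign, a power of $\eta$ times a
product of at most four factors $\sigma^j\xi$, where $\xi$ is one of the
ten other unknowns. A power of $H$ is a monomial. Raising a polynomial to
a power of $p$ does not change its number of terms, so each factor
$\sigma^j\xi$ becomes a polynomial with at most $37$ terms. Hence $G$ has
at most
\[ t_0=2\cdot13\cdot5\cdot37^4+42 \]
terms. Its exponents have polynomially many digits, and $G$ and $K$ can
be computed in polynomial time. Since $G(1)=-1$, the polynomial $G$ is
nonzero. Let $f$ be its quotient by the largest power of $X$ dividing it.
By Proposition~\ref{prop-system}, $f$ has a root in $K$ iff $C$ is
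satisfiable.
\end{proof}

We have made no attempt to keep $t_0$ small.

\section{Applications to reducibility}\label{sec-appl}

Roots can be converted into other kinds of factor at the cost of two
further terms. The passage to two variables in the next lemma is the one
used by Kaltofen and Koiran \cite{KK05}.

\begin{lemma}\label{lem-equiv}
Let $k$ be a subfield of $K=\F_q$, let $f\in k[X]$ have nonzero constant
term, and put $W=X^{q-1}-1$. The following are equivalent.
\begin{enumerate}
\item[(a)] $f$ has a root in $K$.
\item[(b)] $f(X)+YW(X)$ is reducible over $k$.
\item[(c)] $f(X)+YW(X)$ is reducible over an algebraic closure of $k$.
\item[(d)] $f^p+XW^p$ is not squarefree.
\end{enumerate}
\end{lemma}

\begin{proof}
Condition (a) says that $\gcd(f,W)\ne1$, and this does not depend on the
field over which the greatest common divisor is taken. A polynomial of
degree one in $Y$ is reducible iff its two coefficients have a
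nonconstant common factor. This gives the equivalence with (b) and (c).
The derivative of $f^p+XW^p$ is $W^p$, so its repeated roots are the
common roots of $f$ and $W$. This gives the equivalence with (d).
\end{proof}

\begin{theorem}\label{thm-red}
Let $p$ be any prime.
\begin{enumerate}
\item[(a)] The problem {\sc Reducible}$(5)$ is {\em NP}-hard.
\item[(b)] Over any fixed finite field of characteristic $p$, it is
{\em NP}-hard to decide whether a bivariate polynomial with at most
$t_0+2$ terms is reducible.
\end{enumerate}
Both statements remain true for reducibility over the algebraic closure.
\end{theorem}

\begin{proof}
For (a), apply Lemma~\ref{lem-equiv} with $k=K$ to the trinomials of
Algorithm~\ref{alg-tri}. For (b), apply it with $k=\F_p$ to the
polynomials of Theorem~\ref{thm-prime}. The resulting polynomial is
either reducible over $\F_p$ or absolutely irreducible, so the answer is
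the same over every field of characteristic $p$.
\end{proof}

In one variable we obtain the following.

\begin{corollary}\label{cor-uni}
Consider univariate polynomials over finite fields of characteristic $p$,
the field being part of the input.
\begin{enumerate}
\item[(a)] Deciding whether a trinomial and a binomial have a common
factor is {\em NP}-hard.
\item[(b)] Deciding whether a polynomial with five terms has a repeated
factor is {\em NP}-hard. If $p$ is odd, four terms suffice.
\item[(c)] Counting the distinct monic irreducible factors of a
polynomial with at most six terms is {\em \#P}-hard.
\end{enumerate}
Over the fixed field $\F_p$, the problems in (a) and (b) are
{\em NP}-hard for polynomials with at most $t_0+2$ terms.
\end{corollary}

\begin{proof}
Part (a), the first half of (b) and the final statement follow from
Lemma~\ref{lem-equiv} and Theorems~\ref{thm-main} and~\ref{thm-prime}.
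Now let $f=wX^{M-1}-X^{Q-1}+1$ be returned by Algorithm~\ref{alg-tri}.
For odd $p$ put
\[ P=wX^{q(M+1)}-X^{q(Q+1)}+2X^{q+1}-X^2. \]
Then $P'=2(X^q-X)$, and $P(x)=x^2f(x)$ for $x\in\F_q$. So $P/X^2$ has
four terms, and its repeated roots are exactly the roots of $f$ in
$\F_q$. This completes (b).

For (c), let $\omega$ count distinct monic irreducible factors over
$\F_q$, and let $W=X^{q-1}-1$. The number of roots of $f$ in $\F_q$ is
$\omega(f)+(q-1)-\omega(fW)$, and $fW$ has at most six terms.
\end{proof}

\noindent{\bf Remark}. For odd $p$ the number four in (b) is best
possible unless P $=$ NP. Let $f=c_0+c_1X^a+c_2X^b$ with
$c_0c_1c_2\ne0$. If $p$ divides both $a$ and $b$, then $f$ is a $p$th
power. If $a\equiv b\not\equiv0\pmod p$, then $af-Xf'=ac_0$, and $f$ is
squarefree. In the remaining case the equations $f=Xf'=0$ are equivalent
to $X^a=u$, $X^b=v$ for easily computed $u,v\in\F_q$. These have a
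nonzero solution iff $uv\ne0$ and $u^{b/g}=v^{a/g}$, where
$g=\gcd(a,b)$.

\medskip

Let us return to the polytope method of \cite{GL01}. The Newton polygon
of $f+YW$ is the trapezoid with vertices $(0,0)$, $(\deg f,0)$, $(0,1)$
and $(q-1,1)$. It has height one, so in any integral decomposition one
summand is a horizontal segment, and every integral length up to
$\min(\deg f,q-1)$ occurs. Describing the decompositions is thus trivial.
Theorem~\ref{thm-red} shows that it is nevertheless NP-hard to tell
whether any of them comes from a factorization. Gao and Lauder suggest
refining their method by using the factorizations of the polynomials
attached to the edges. Here the two horizontal edges carry $f$ and $W$,
and by Corollary~\ref{cor-uni}(a) it is already NP-hard to decide whether
these have a factor in common.

Gao and Lauder also discuss a problem of Sturmfels, which asks one to
determine the supports of the factors of a sparse polynomial from its own
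support. Over $\F_2$ a polynomial is determined by its support. By
Theorem~\ref{thm-red}(b), the problem over that field is NP-hard even
when the support consists of a bounded number of points in the plane.

\section{Conclusion}

In every fixed characteristic, detecting a linear factor is easy for
binomials and NP-complete for trinomials. Five terms make bivariate
reducibility NP-hard, and a bounded number of terms suffices even when
all coefficients lie in the prime field. So, unless P $=$ NP, root
detection, squarefreeness and bivariate reducibility over finite fields
admit no algorithm that runs in polynomial time for each fixed number of
terms.

Several questions remain. Our reductions depend on subfields and traces,
and say nothing about trinomials modulo a large prime. We do not know the
complexity of {\sc Reducible}$(4)$, nor whether $t_0$ can be lowered to
three in Theorem~\ref{thm-prime}. Finally, it is still open whether
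reducibility of sparse univariate polynomials over finite fields is
NP-hard. A reduction would have to produce sparse polynomials of very
large degree that are provably irreducible on every negative instance,
and our constructions control only the factors of small degree.

\begin{thebibliography}{99}

\bibitem{BCR16} J. Bi, Q. Cheng and J. M. Rojas, Sublinear root detection
and new hardness results for sparse polynomials over finite fields,
{\it SIAM J. Comput.} 45 (2016), 1433--1447. arXiv:1204.1113.

\bibitem{BFS99} J. F. Buss, G. S. Frandsen and J. O. Shallit, The
computational complexity of some problems of linear algebra,
{\it J. Comput. System Sci.} 58 (1999), 572--596.

\bibitem{CFGHQ26} Y. Cao, R. Feng, X.-S. Gao, Q.-L. Huang and R. Qiu,
Sparse polynomial GCD cannot be computed in fixed-output polynomial time,
arXiv:2606.12144, 2026.

\bibitem{CGHN26} Y. Cao, X.-S. Gao, Q.-L. Huang and J. Nie,
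Irreducibility testing of sparse polynomials over integers is NP-hard and
probabilistic polynomial time, arXiv:2610.37179, 2026.

\bibitem{CW12} Q. Cheng and D. Wan, A deterministic reduction for the gap
minimum distance problem, {\it IEEE Trans. Inform. Theory} 58 (2012),
6935--6941.

\bibitem{FGS08} M. Filaseta, A. Granville and A. Schinzel, Irreducibility
and greatest common divisor algorithms for sparse polynomials, in
{\it Number Theory and Polynomials}, London Math. Soc. Lecture Note Ser.
352, Cambridge University Press, 2008, 155--176.

\bibitem{GL01} S. Gao and A. G. B. Lauder, Decomposition of polytopes and
polynomials, {\it Discrete Comput. Geom.} 26 (2001), 89--104.
arXiv:math/0012099.

\bibitem{GKS96} J. von zur Gathen, M. Karpinski and I. Shparlinski,
Counting curves and their projections, {\it Comput. Complexity} 6
(1996/97), 64--99.

\bibitem{KK05} E. Kaltofen and P. Koiran, On the complexity of factoring
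bivariate supersparse (lacunary) polynomials, in {\it Proc. ISSAC 2005},
ACM, 208--215.

\bibitem{KaSh99} M. Karpinski and I. Shparlinski, On the computational
hardness of testing square-freeness of sparse polynomials, in
{\it Proc. AAECC-13}, Lecture Notes in Comput. Sci. 1719, Springer, 1999,
492--497.

\bibitem{Kat89} N. M. Katz, An estimate for character sums,
{\it J. Amer. Math. Soc.} 2 (1989), 197--200.

\bibitem{KiSh99} A. Kipnis and A. Shamir, Cryptanalysis of the HFE public
key cryptosystem by relinearization, in {\it Proc. CRYPTO '99}, Lecture
Notes in Comput. Sci. 1666, Springer, 1999, 19--30.

\bibitem{Len99} H. W. Lenstra, Jr., Finding small degree factors of
lacunary polynomials, in {\it Number Theory in Progress}, Vol. 1,
de Gruyter, 1999, 267--276.

\bibitem{LN97} R. Lidl and H. Niederreiter, {\it Finite Fields}, 2nd ed.,
Cambridge University Press, 1997.

\bibitem{Pla84} D. A. Plaisted, New NP-hard and NP-complete polynomial
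and integer divisibility problems, {\it Theoret. Comput. Sci.} 31 (1984),
125--138.

\bibitem{Sho90} V. Shoup, New algorithms for finding irreducible
polynomials over finite fields, {\it Math. Comp.} 54 (1990), 435--447.

\bibitem{Val79} L. G. Valiant, The complexity of enumeration and
reliability problems, {\it SIAM J. Comput.} 8 (1979), 410--421.

\end{thebibliography}

\end{document}
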